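\documentclass[10pt]{amsart}
\usepackage{amscd,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\op}{\operatorname}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\RHom}{\op{RHom}}
\newcommand{\End}{\op{End}}
\newcommand{\GL}{\op{GL}}
\newcommand{\SL}{\op{SL}}
\newcommand{\Sp}{\op{Sp}}
\newcommand{\GSp}{\op{GSp}}
\newcommand{\GSpin}{\op{GSpin}}
\newcommand{\Bun}{\op{Bun}}
\newcommand{\Div}{\op{Div}}
\newcommand{\Eis}{\op{Eis}}
\newcommand{\CT}{\op{CT}}
\newcommand{\Ind}{\op{Ind}}
\newcommand{\Res}{\op{Res}}
\newcommand{\Irr}{\op{Irr}}
\newcommand{\tr}{\op{tr}}
\newcommand{\wh}{\op{wh}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\R}{\mathcal R}
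\newcommand{\hG}{\hat G}
\newcommand{\g}{\hat{\mathfrak g}}
\newcommand{\fl}{\mathfrak l}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\L}{\mathcal L}

\title[LLC for groups of classical type]{The local Langlands conjecture for\\ all groups of classical type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the local Langlands conjecture for every connected reductive $p$-adic group whose simple factors are of type $A$, $B$, $C$ or (non-trialitarian) $D$. There is no restriction on $p$, the center, the isogeny class or the inner form. The correspondence refines that of Fargues and Scholze, its fibers are indexed by representations of component groups, and its tempered $L$-packets are stable. We deduce it from the endoscopic classification for quasi-split classical groups, by showing that the conjecture for the discrete series passes in both directions between a group and its simply connected derived group.
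\end{abstract}

\maketitle

\section{\bf Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$, with Galois group $\Gamma$ and Weil group $W$. For a connected reductive group $G$ over $F$, write $\Pi(G)$ for the set of irreducible smooth representations of $G(F)$, and $\Phi(G)$ for the set of $\hG$-conjugacy classes of relevant $L$-parameters
\[ \phi: W\times \SL_2(\C)\longrightarrow {}^LG. \]
The local Langlands conjecture asks for a natural surjection $\Pi(G)\to\Phi(G)$ and predicts its fibers. Let $S_\phi$ be the centralizer of $\phi$ in $\hG$. Let $A_\phi$ be the component group of the preimage in $\hG_{sc}$ of the image of $S_\phi$ in $\hG_{ad}$. Fix a character $\zeta_G$ of $Z(\hG_{sc})$ extending the Kottwitz invariant of the inner form $G$. Then the fiber over $\phi$ should be indexed by the set $\Irr(A_\phi,\zeta_G)$ of irreducible representations of $A_\phi$ on which $Z(\hG_{sc})$ acts by $\zeta_G$.

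For $\GL_n$ this is due to Harris--Taylor and Henniart. Twisted endoscopy gives the quasi-split symplectic, orthogonal and unitary groups \cite{A3,Mok}, and the stable packets of quasi-split general spin groups \cite{Moe}. Changing the isogeny class has been done case by case. Gelbart--Knapp \cite{GK} and Hiraga--Saito \cite{HS} descended to $\SL_n$ and its inner forms. Gan and Takeda \cite{GT} descended from $\GSp_4$ to $\Sp_4$, and observed in \cite[Remark 2.11]{GT} that their argument would reach the spin groups if restriction were multiplicity free. In general it is not expected to be, since the component groups of spin groups can be non-abelian. In the other direction, Xu \cite{Xu} constructed the packets of $\GSp_{2n}$ up to quadratic twists.

Say that $G$ is of {\bf classical type} if $G_{ad}$ is a product of Weil restrictions of absolutely simple groups of type $A$, $B$, $C$ or $D$, other than ${}^3D_4$ and ${}^6D_4$. This includes the special unitary, spin, half-spin, similitude and adjoint groups, and all their inner forms. Let $\lambda_\pi$ denote the semisimple parameter attached to $\pi$ by Fargues and Scholze \cite{FS}, and put $\phi^{ss}(w)=\phi(w,\op{diag}(|w|^{1/2},|w|^{-1/2}))$.
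\vskip 10pt

\noindent{\bf \underline{Main Theorem}}\\
Let $G$ be of classical type. There is a surjective map
\[ \L:\Pi(G)\longrightarrow \Phi(G), \]
and for each $\phi$ a bijection $\rho\mapsto\pi_\rho$ from $\Irr(A_\phi,\zeta_G)$ to the fiber $\Pi_\phi$, with the following properties.
\vskip 5pt

\noindent (i) $\L(\pi)^{ss}=\lambda_\pi$.
\vskip 5pt

\noindent (ii) $\pi$ is tempered (resp.\ in the discrete series) if and only if $\L(\pi)$ is tempered (resp.\ discrete), and $\L$ respects the Langlands classification. Properties (i) and (ii) determine $\L$.
\vskip 5pt

\noindent (iii) $\L$ is compatible with homomorphisms inducing an isomorphism of adjoint groups. On the discrete series of $\GL_n$ and of the quasi-split groups $\Sp_{2n}$, $\op{U}_n$, $\GSpin_m$, it is the known correspondence (which for even $m$ is defined up to the outer automorphism).
\vskip 5pt

\noindent (iv) If $\phi$ is tempered, then $\sum_\rho \dim\rho\cdot\Theta_{\pi_\rho}$ is stable. If moreover $G$ is quasi-split, then $\Pi_\phi$ has exactly one generic member for each Whittaker datum.
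\vskip 5pt

\noindent (v) If $\phi$ is discrete, the formal degree of $\pi_\rho$ is proportional to $\dim\rho$.
\vskip 10pt

For discrete $\phi$ the bijection is given by Hecke operators (Corollary \ref{C:discrete}). For other $\phi$ it also depends on a choice of intertwining operators. We do not prove the endoscopic character identities, and we do not treat exceptional or trialitarian groups. We use \cite{A3,Mok} as published, so we inherit their reliance on the twisted weighted fundamental lemma; see \cite{AGIKMS}. Sections 2--6 do not use these works and apply to groups of every type.

Compatibility with \cite{FS} was known for $\GL_n$, for $\GSp_4$ and $\Sp_4$ under conditions on $F$ \cite{Ham}, and for unitary and special orthogonal groups \cite{Peng,DHKZ}. Those proofs use Shimura varieties. Explicit correspondences for tame groups are the subject of \cite{Kal2,CF,Tame}; the construction of supercuspidal representations underlying that approach is known to be exhaustive when $p$ does not divide the order of the Weyl group.

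The proof replaces multiplicity one for restriction by an inequality. We impose Casselman's criterion on the geometric constant terms of a sheaf on $\Bun_G$. The resulting {\em square-integrable sheaves} are stable under Hecke operators, and they form a semisimple category whose simple objects are the discrete series (\S\ref{S:L2}). A commutation relation for the Lefschetz operator (\S\ref{S:Lef}) shows that each block of this category consists of the projective representations of a subgroup of $S_\phi$ (\S\ref{S:param}). Each block therefore carries a stable character of squared norm at most $\#S_\phi/Z(\hG)^\Gamma$. The conjecture amounts to there being one block, with an extremal stable character. This can be transported between a group and its derived group by the exact sequence of \cite{GK,GT} (\S\ref{S:derived}), and it remains to check it for one group of each type (\S\ref{S:classical}). Along the way we prove, for every $G$, that the Fargues--Scholze parameter of a tempered representation comes from a tempered $L$-parameter. The analogue in positive characteristic is due to Gan--Harris--Sawin \cite{GHS}.

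Several ideas are borrowed. The truncation in \S\ref{S:L2} is modeled on weighted cohomology \cite{GHM}. The Lefschetz operator goes back to Ginzburg \cite{Gi}, and its commutation relation reflects the factorization structure of the derived Satake category. Deducing stability from the character formula of \cite{HKW} is an idea of Fu, and we use the form given to it by Kazhdan--Varshavsky \cite{KV}.

\section{\bf Preliminaries}\label{S:prelim}

We identify $\overline{\mathbb Q}_\ell$ with $\C$ for some $\ell\ne p$. Until \S\ref{S:properties}, the group $G$ is quasi-split with simply connected derived group; its Levi subgroups then have the same properties. Put
\[ Z=Z(\hG)^\Gamma,\qquad \bar S_\phi=S_\phi/Z,\qquad \g=\op{Lie}\hG_{der}. \]
Discrete series are unitary, and discrete parameters are tempered. A tempered $\phi$ is determined by $\phi^{ss}$: polar decomposition recovers $\phi|_W$ and the neutral element of the $\mathfrak{sl}_2$-triple, and these determine the triple up to conjugacy.

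We use the following results of \cite[Chapters III--VI, IX]{FS}.
\begin{enumerate}[(F1)]
\item $\Bun_G$ has strata $i_b:\Bun_G^b\to\Bun_G$, $b\in B(G)$, and sheaves on $\Bun_G^b$ are complexes of smooth representations of $G_b(F)$. We write $b'<b$ if $b'$ is more generic than $b$. Each connected component has one basic stratum, which is open, and the components are indexed by the characters $\kappa(b)$ of $Z$.
\item There are Hecke functors $T_V$, $V\in\op{Rep}\hG$, monoidal in $V$ and preserving compact and ULA objects. If $V,V'$ are representations of (a finite Galois form of) ${}^LG$, then $T_VT_{V'}\cong T_{V'}T_V$ carries a continuous action of $W\times W$, whose restriction to the diagonal is the action on $T_{V\otimes V'}$. We choose the sign of $\kappa$ so that $T_V$ translates components by the central character of $V$. (The other sign replaces $\rho$ by its dual below.)
\item The parameter $\lambda_\pi$ is defined by excursion operators, which are endomorphisms of the identity functor commuting with all $T_V$. It is compatible with twists, central characters, products, Weil restriction, parabolic induction, maps inducing an isomorphism of adjoint groups, and the normalized restriction to strata. For $\GL_n$ it is the usual semisimplified parameter.
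\end{enumerate}
Call a sheaf {\bf locally finite} if it is supported on finitely many components and all its stalks have cohomology of finite total length. On a quasi-compact open substack, this means compact and ULA. So $T_V$ preserves local finiteness.

Let $A_M$ be the split center of a Levi subgroup $M$, let $T$ be a minimal Levi subgroup, and put $\mathfrak a=X_*(A_T/A_G)\otimes\mathbb R$. Each $y\in\mathfrak a$ defines a parabolic subgroup $P_y$ with Levi factor $M_y$. Let $\Eis_y$ be the normalized geometric Eisenstein functor $\Eis_{P_y!}$, and $\CT_y$ its right adjoint. For basic $c\in B(M_y)$ put
\[ J_{y,c}(\F)=i_c^*\CT_y(\F). \]
We work in the sheaf theory of \cite{HHS}, and use the following results from \cite[Theorem 1.2.1 and \S2]{HHS}.
\begin{enumerate}[(E1)]
\item For small $t>0$ we have $\CT_{y+ty'}=\CT^{M_y}_{y'}\circ\CT_y$. If $\F$ is locally finite, then $J_{y,c}(\F)$ has finite length. (It depends only on a quasi-compact open substack, and on each component $\CT_y$ preserves compact and ULA objects.)
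\item If the image $b$ of $c$ in $B(G)$ is basic, then $J_{y,c}(\F)$ is the normalized Jacquet module of $i_b^*\F$ for the parabolic subgroup opposite to $P_y$.
\item Every $b$ is the image of a basic $c\in B(M_\nu)$, where $\nu=\nu_c$ is the Newton point. The functors $J_{\nu,c}$ and $J_{-\nu,c}$ are then, in some order, the stalk $i_b^*$ and the costalk $i_b^!$, both normalized by the same shift and modulus character.
\end{enumerate}

\section{\bf Square-integrable Sheaves}\label{S:L2}

A finite length complex $K$ of representations of $M_c(F)$ is a direct sum of parts $K_\eta$, indexed by the exponents $\eta\in X^*(A_M)\otimes\mathbb R$. On $K_\eta$ the generalized eigencharacters of $A_M(F)$ have absolute value $|\eta|$. All sheaves in this section are locally finite with exponents trivial on $A_G$. We write $K^{y\ge0}$ for the sum of the $K_\eta$ with $\la\eta,y\ra\ge0$. For $b\in B(G)$, consider the condition
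\[ (C_b)\qquad J_{y,c}(\F)^{y\geq 0}=0\quad\text{for all $y\neq0$ and all basic $c\in B(M_y)$ with image $b$.} \]
We call $\F$ {\bf square-integrable} if $(C_b)$ holds for all $b$. For basic $b$, by (E2) and Casselman's criterion, $(C_b)$ says that all constituents of $i_b^*\F$ are discrete series.

\begin{Lem}\label{L:wall}
Suppose that $(C_{b'})$ holds for all $b'<b$. Let $y\ne0$, and let $c\in B(M_y)$ be any element with image $b$. Then
\[ (i_c^!\CT_y\F)^{y\ge0}\cong(i_c^*\CT_y\F)^{y\ge0}. \]
If $(C_b)$ also holds, both sides vanish.
\end{Lem}
\begin{proof}
We use induction on $b$. If $c'<c$, then $\nu_{c'}$ is shorter than $\nu_c$, so the image of $c'$ is $<b$. Hence all exponents of $A_{M_y}$ on the restriction of $\CT_y\F$ to the finitely many strata $c'<c$ satisfy $\la\eta,y\ra<0$. The cone of $i_c^!\to i_c^*$ is a functor of this restriction, compatibly with the action of $A_{M_y}(F)$. This gives the isomorphism.

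If $c$ is basic, the vanishing is $(C_b)$. Otherwise, by (E1) and (E3), the stalk and costalk are the functors $J$ attached to $y\pm t\nu_c$. An exponent which is non-negative on $y$ is non-negative on one of $y\pm t\nu_c$. By $(C_b)$ it is absent from one side, and so from both.
\end{proof}

\begin{Lem}\label{L:Hecke}
If $\F$ is square-integrable, so is $T_V\F$.
\end{Lem}
\begin{proof}
Let $P=P_y$, $M=M_y$, and let $\mathcal B$ be a sheaf on $\Bun_M$. We recall the usual filtration of $T_{V^*}\Eis_y\mathcal B$. This sheaf is computed on the stack of $P$-bundles together with a bounded modification of the induced $G$-bundle. The $P$-structure extends uniquely across the modification, and the degree of the resulting modification of $M$-bundles defines a finite stratification. On each stratum, integrate first along $\op{Gr}_P\to\op{Gr}_M$. This replaces the Satake sheaf by a component of its constant term, which is a shifted Satake sheaf for $M$ \cite[VI.7]{FS}. So $T_{V^*}\Eis_y\mathcal B$ has a finite filtration with graded pieces shifts of $\Eis_yT_{V_i}\mathcal B$, where $V^*|_{\hat M}=\bigoplus V_i$.

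Take $\mathcal B=i_{c!}\sigma$, where $c$ is basic and $\sigma$ is irreducible with exponent $\eta$, $\la\eta,y\ra\ge0$. Then $T_{V_i}\mathcal B$ is extended by zero from a quasi-compact open substack, and $A_M(F)$ acts on it with exponent $\eta$. By Lemma \ref{L:wall}, $\RHom(T_{V_i}\mathcal B,\CT_y\F)=0$. By adjunction $\RHom(\sigma,J_{y,c}(T_V\F))=0$. As this holds for all such $\sigma$, we get $J_{y,c}(T_V\F)^{y\ge0}=0$.
\end{proof}

Call a semisimple parameter $\lambda$ {\bf induced} if it comes from the parameter of a discrete series of $M_c(F)$, for some proper Levi subgroup $M$ and basic $c\in B(M)$.

\begin{Prop}\label{P:extension}
Restriction to the basic strata is fully faithful on square-integrable sheaves. If $\pi$ is a discrete series on a basic stratum and $\lambda_\pi$ is not induced, then $\pi$ extends to a square-integrable sheaf $\F_\pi$.
\end{Prop}
\begin{proof}
Let $\F,\F'$ be square-integrable and let $b$ be non-basic. By (E3), the exponents of $i_b^*\F$ and of $i_b^!\F'$ take strictly opposite signs on $\nu_b$. So $\RHom(i_b^*\F,i_b^!\F')=0$, and the first claim follows by excision.

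We construct $\F=\F_\pi$ one stratum at a time. Suppose it is defined on an open substack $j:U\to\Bun_G$, and let $b$ be the next stratum. The complex $i_b^*j_*\F=i_b^!j_!\F[1]$ has finite length. For any decomposition $K'\oplus K''$ of it, there is an extension of $\F$ with stalk $K'$ and costalk $K''[-1]$. Writing $J_{\pm\nu}$ for the two functors in (E3), we can thus arrange that
\begin{equation}\label{E:trunc}
\la\eta,\nu\ra<0\ \text{ on } J_\nu(\F),\qquad \la\eta,\nu\ra\ge0\ \text{ on } J_{-\nu}(\F).
\end{equation}
The excursion operators act on all stalks and costalks with generalized eigenvalue $\lambda_\pi$.

We prove $(C_b)$ by induction on $b$, the basic case being known. Let $c$ be basic in $M=M_y$ with image $b$, put $\nu=\nu_c\ne0$, and let $\la\eta,y\ra\ge0$. Put $y_1=\nu$ if $\la\eta,\nu\ra\ge0$, and $y_1=-\nu$ otherwise. Then $\eta$ is non-negative on the segment $y_s=(1-s)y+sy_1$, $0\le s\le1$.

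Suppose first that the segment avoids $0$. For all but finitely many $s$ we have $M_{y_s}=M$, and $J_{y_s,c}$ is constant between consecutive exceptional values. At an exceptional $s<1$, the centralizer of $\nu$ in $M_{y_s}$ is $M$. So the functors on the two sides of $s$ are the stalk and costalk of $\CT_{y_s}$ at the image of $c$. Their $\eta$-parts agree by Lemma \ref{L:wall}. For $s$ close to $1$, (E1) and (E2) show that $J_{y_s,c}(\F)$ is a Jacquet module of $J_{y_1}(\F)$, so its $\eta$-part is zero by \eqref{E:trunc}. Hence $J_{y,c}(\F)_\eta=0$.

The segment meets $0$ only if $y$ is a negative multiple of $\nu$ and $\la\eta,\nu\ra=0$. So it remains to show that the part $K$ of $J_{-\nu}(\F)$ with $\la\eta,\nu\ra=0$ vanishes. Apply the case already treated to $y=-\nu+ty'$, with $y'$ not proportional to $\nu$. It shows that the Jacquet module of $K$ attached to $y'$ has only exponents with $\la\eta,y'\ra<0$. If $\dim A_{M_\nu}/A_G>1$, we take $\pm y'$ central in $M_\nu$ and get $K=0$. Otherwise the constituents of $K$ have unitary central character and satisfy Casselman's criterion. They are thus discrete series of $G_b(F)$ whose parameters give $\lambda_\pi$. As $\lambda_\pi$ is not induced, $K=0$.
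\end{proof}

Fix $\lambda$ which is not induced. The lattice $\Xi=\varpi^{X_*(A_G)}\subset A_G(F)$, with $\varpi$ a uniformizer, acts on every $G$-bundle, and $\lambda$ determines a character of $\Xi$. Let $\D_\lambda$ be the category of square-integrable sheaves with parameter $\lambda$ on which $\Xi$ acts by this character. We mean this in the derived sense, so these are twisted sheaves on $\Bun_G/B\Xi$. Discrete series with such a central character have no higher extensions \cite{Mey}. So we have proved:

\begin{Cor}\label{C:ss}
$\D_\lambda$ is stable under Hecke operators. Its objects are finite direct sums of shifts of the $\F_\pi$ with $\lambda_\pi=\lambda$, and $\RHom(\F_\pi,\F_{\pi'})=\Hom(\pi,\pi')$.
\end{Cor}

\section{\bf The Lefschetz Operator}\label{S:Lef}

Let $\mathcal H=L^+G_{ad}\backslash\op{Gr}_G$ be the local Hecke stack over $\Div^1$, and $\mathcal H^0$ its neutral component. Since we divide by the adjoint group, sheaves on $\mathcal H$ and maps between them act on sheaves on $\Bun_G/B\Xi$. For cocharacters of $T$ put $(\mu,\mu')=\sum_\alpha\la\alpha,\mu\ra\la\alpha,\mu'\ra$, the sum being over all absolute roots.

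There is a class $\mathfrak c\in H^2(\mathcal H^0,\C(1))$ with the following properties over a geometric point.
\begin{enumerate}[$\bullet$]
\item It is additive under composition of modifications.
\item On modifications of $T$-bundles of type $\mu$, it is the Chern class of the character $(\mu,\cdot)$ of $T$.
\end{enumerate}
Indeed, on the Witt vector Hecke stack, the determinant line bundle \cite{BS} of the adjoint representation, or its inverse, has these properties. We transport its Chern class by \cite[VI.6.7]{FS}. The geometric cohomology is even and injects into the equivariant cohomology of the $T$-fixed points, so this class is $W$-invariant. It descends to $\Div^1$ because the geometric $H^1$ and $H^3(W,\C(1))$ vanish.

For a representation $V$ of ${}^LG$ trivial on $Z(\hG)$, cup product with $\mathfrak c$ gives a $W$-equivariant natural transformation
\[ \eps:T_V\longrightarrow T_V[2](1). \]
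Let $\Delta_*$ be the Gysin map of the diagonal in $\Div^1\times\Div^1$. It sends $W$-equivariant maps to $W\times W$-equivariant maps, raising the degree by $2$ and the Tate twist by $1$.

\begin{Prop}\label{P:comm}
Let $V'$ be a representation of ${}^LG$. There is $\Omega\in\End_{{}^LG}(V\otimes V')$ such that
\[ \eps(T_{V'}\F)-T_{V'}(\eps(\F))=\Delta_*\Omega \]
as $W\times W$-equivariant maps on $T_VT_{V'}\F$. If $V=\g$, there is a linear automorphism $\gamma$ of $\g$, scalar on each simple factor, such that
\[ \tr_V((z\otimes1)\Omega)=\gamma(z)|_{V'}\qquad(z\in\g). \]
\end{Prop}
\begin{proof}
The Satake sheaf $\mathcal S$ of $V\boxtimes V'$ is the pushforward of a convolution in either order. The two terms on the left come from two maps $\mathcal S\to\mathcal S[2](1)$, given by cup product with $\mathfrak c$ on the two convolution stacks. Away from the diagonal, the two stacks and the two maps coincide. So the difference lifts canonically to a map with support on the diagonal. Since $\mathcal S$ is ULA over the base, $\Delta^!\mathcal S[2](1)=\Delta^*\mathcal S$. The lift is therefore an endomorphism $\Omega$ of the Satake sheaf $\Delta^*\mathcal S$ of $V\otimes V'$, and the difference is $\Delta_*\Omega$.

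This construction is \'etale local along the diagonal, so to compute $\Omega$ we may assume $G$ split. Fix the second leg at a geometric point $x'$, let the first leg $x$ vary in $X=\Div^1_C$, and trivialize the initial bundle. The compactly supported cohomology of $\mathcal S$ along a semi-infinite orbit is a weight space of $V\otimes V'$, placed in a single degree. On it our two maps become matrices with entries in $H^2(X,\C(1))=\C[x']$, and their difference is $\Omega\cdot[x']$.

In either convolution space, the preimage of this orbit is stratified by the degrees $\mu$ at $x$ and $\mu'$ at $x'$. So each matrix is block triangular for the decomposition into the spaces $V_\mu\otimes V'_{\mu'}$. On a stratum all bundles have Borel reductions. The class $\mathfrak c$ is pulled back from modifications of $T$-bundles, onto which the stack of modifications of Borel bundles is contracted by $\mathbb G_m$. There $\mathfrak c$ is the Chern class of the fiber at $x$ of the line bundle attached to $(\mu,\cdot)$, plus a class on $X$ depending only on $\mu$.

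In one order the $T$-bundle being modified at $x$ is trivial. In the other it has been modified by $\mu'$ at $x'$. The Chern class of $\mathcal O(x')$ is a non-zero multiple of $[x']$. Hence the diagonal block of $\Omega$ on $V_\mu\otimes V'_{\mu'}$ is the scalar $a(\mu,\mu')$, for a constant $a\ne0$.

For $z$ in the Cartan subalgebra, $\tr_V(z\Omega)$ involves only these blocks. It acts on $V'_{\mu'}$ by $a\sum_\mu\dim V_\mu\,\mu(z)(\mu,\mu')$. By Weyl invariance and positivity, this is $\mu'(\gamma(z))$ with $\gamma$ as stated. The formula for all $z$ follows by $\hG$-equivariance.
\end{proof}

If the Weil group actions are forgotten, $\Delta_*\Omega$ becomes zero, so $\eps$ commutes with all $T_{V'}$. By additivity of $\mathfrak c$, it is then a derivation with respect to tensor products in $V$.

\section{\bf Parameters of the Discrete Series}\label{S:param}

Let $\lambda$ be the parameter of a discrete series, and assume it is not induced. Say that $\pi$ and $\pi'$ lie in the same {\bf block} if a shift of $\F_{\pi'}$ is a summand of some $T_V\F_\pi$. By adjunction this is an equivalence relation. The main result of this section is:

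\begin{Thm}\label{T:blocks}
We have $\lambda=\phi^{ss}$ for a discrete parameter $\phi$. For each block there are a subgroup $Z\subset H\subset S_\phi$, a $2$-cocycle $\alpha$ of $H/Z$, and a bijection $\pi\mapsto\tau_\pi$ from the block to the irreducible algebraic $\alpha$-projective representations of $H$, such that the total multiplicity of $\F_{\pi'}$ in $T_V\F_\pi$ is the multiplicity of $\tau_{\pi'}$ in $V\otimes\tau_\pi$.
\end{Thm}

We prove this in three steps. Let $\F_i$ be the simple objects of the block, with one of them called $\F_0$, and write $\Hom^*$ for maps of all degrees.
\vskip 10pt

\noindent\underline{\textbf{The algebra of a block}}
\vskip 5pt

Let $V$ run over the irreducible representations of $\hG$, and put
\[ P(\F)=\bigoplus_V V^*\otimes\Hom^*(\F_0,T_V\F),\qquad \R=P(\F_0). \]
Then $\R$ is a graded algebra with an action of $\hG$ and $\R^{\hG}=\C$. Each $P(\F)$ is an equivariant right $\R$-module, and $P(T_V\F)=V\otimes P(\F)$. The functor $P$ is fully faithful for $\Hom^*$ on sums of shifts of the $\F_i$. By Corollary \ref{C:ss}, every non-zero equivariant map $V\otimes\R\to\R$ has a section. So $\R$ has no $\hG$-stable right ideals other than $0$ and $\R$.

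The automorphisms $w\in W$ of $T_V$ and the operators $\eps$ commute with all $T_{V'}$. They therefore give matrices in $\End(V)\otimes\R$ with even central entries. These entries generate a commutative subalgebra $\mathcal Z$. It is finitely generated, because $\Hom^*(T_V\F_0,T_V\F_0)$ is finite dimensional and it suffices to use faithful representations. By the Tannakian formalism, a point of $\op{Spec}\mathcal Z$ is a pair $(\varphi,e)$. Here $\varphi:W\to{}^LG$ is an $\ell$-adically continuous parameter with semisimplification $\lambda$, and $e\in\g(1)$ is fixed by $\varphi(W)$.

Every non-zero $\hG$-stable ideal of $\mathcal Z$ generates $\R$. Applying this to the nilradical and the minimal primes shows that $\mathcal Z$ is a domain. Applying it to the ideal of denominators of an invariant rational function shows that this function lies in $\R^{\hG}=\C$. By Rosenlicht's theorem, $\op{Spec}\mathcal Z$ has an open orbit. The ideal of the boundary also generates $\R$, so $\R$ is the algebra of sections of a sheaf on this orbit.

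Fix $(\varphi,e)$ in the open orbit, with stabilizer $S$, and let $\R_0$ be the fiber of $\R$ there. Then $\R=\Ind_S^{\hG}\R_0$, and $\R_0$ is $\Z/2$-graded. As the orbit is quasi-affine, $\R_0$ has no $S$-stable right ideals other than $0$ and $\R_0$. Let $\Phi(\F)$ be the fiber of $P(\F)$, and put $P_i=\Phi(\F_i)$. The functor $\Phi$ is fully faithful into $S$-equivariant projective $\R_0$-modules. We have $\Phi(T_V\F)=V\otimes\Phi(\F)$, with $W$ acting by $\varphi$ and $\eps$ by $e$.

\begin{Lem}\label{L:odd}
Let $\xi_i$ be odd endomorphisms of the $\R_0$-modules $P_i$. Suppose that for all $V'$ and $j$, the endomorphism which they induce on $\Phi(T_{V'}\F_j)=V'\otimes P_j$ is $1\otimes\xi_j$. Then all $\xi_i$ vanish.
\end{Lem}
\begin{proof}
The element $\xi_0\in\R_0$ supercommutes with the matrix entries of all maps $\F_0\to T_{V'}\F_0$, and these span $\R_0$. A finite dimensional $S$-stable space of odd supercentral elements generates a nilpotent stable ideal. So $\xi_0=0$. Every $P_i$ is a summand of some $V'\otimes P_0$, so $\xi_i=0$.
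\end{proof}

\noindent\underline{\textbf{Finiteness of the stabilizer}}

\begin{Prop}\label{P:finite}
The parameter $\varphi$ is Frobenius-semisimple, and $S/Z$ is finite.
\end{Prop}
\begin{proof}
We now keep track of the derived action of $W$. Write $T_V\F_j=\bigoplus_i\F_i\otimes M_{ij}$, where $M_{ij}$ is a perfect complex with a continuous action of $W$. Regard $\Phi(T_V\F_j)=\bigoplus_i P_i\otimes M_{ij}$ as a complex of $\R_0$-modules with $W$-action. Its total cohomology is $V\otimes P_j$.

Since $W$ has cohomological dimension $2$, the only obstruction to splitting this complex is its $k$-invariant, which lies in $H^2(W,\End V)\otimes\End(P_j)$. It is odd, since it connects adjacent degrees. As $T_{V'}$ commutes with $T_V$ equivariantly, its components satisfy the hypothesis of Lemma \ref{L:odd}. So it vanishes. Choose splittings
\[ s_{V,j}:\Phi(T_V\F_j)\cong V\otimes P_j \]
inducing the given identifications on cohomology.

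Take $V=\g$. Under $s_{V,j}$ we can write
\[ \eps(\F_j)=e+\eps_j^1+\eps_j^2,\qquad \eps_j^n\in H^n(W,\End V(1))\otimes\End(P_j), \]
with $\eps^1_j$ having odd coefficients. Applying the splittings in the two orders gives two identifications of $\Phi(T_VT_{V'}\F_j)$ with $(V\boxtimes V')\otimes P_j$. They differ by
\[ g=1+\sum_{m+n>0}g_{mn},\qquad g_{mn}\in H^m(W,\End V)\otimes H^n(W,\End V')\otimes\End(P_j). \]
Put $u=s_{V',j}$, let $u_0$ be the map it induces on cohomology, and let $\eps_\bullet=e+\eps^1_\bullet+\eps^2_\bullet$ be the direct sum of the $\eps(\F_i)$ over the summands of $T_{V'}\F_j$. Proposition \ref{P:comm} says that, modulo terms of total degree at least $3$,
\begin{equation}\label{E:main}
u\,\eps_\bullet\,u^{-1}g-g\,(e+\eps^1_j+\eps^2_j)=\Delta_*\Omega.
\end{equation}
Note that $u$ commutes with $e$, because they act on different tensor factors.

In bidegree $(1,0)$ we get $u_0\eps^1_\bullet u_0^{-1}-\eps_j^1+[e,g_{10}]=0$. So Lemma \ref{L:odd} applies to the components of the $\eps^1_j$ in the cokernel of $\op{ad}e$, and each $\eps_j^1$ lies in the image of $\op{ad}e$. After changing the splittings $s_{V,j}$, we may assume that all $\eps^1_j=0$. Then \eqref{E:main} gives
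\begin{align}
u_0\eps_\bullet^2u_0^{-1}-\eps_j^2+[e,g_{20}]&=(\Delta_*\Omega)_{20},\label{E:20}\\
[e,g_{11}]&=(\Delta_*\Omega)_{11}.\label{E:11}
\end{align}
Let $\int$ be the trace map $H^2(W,\C(1))\to\C$ in the first variable. The projection formula gives
\[ \textstyle\int\tr_V(a\cup\Delta_*\Omega)=\tr_V(a\Omega)\qquad\text{for }a\in H^*(W,\End V). \]
Let $z\in\g\cap\op{Lie}S$. It commutes with $\varphi(W)$ and $e$, so $\tr_V(z[e,\cdot])=0$. Put $D_j(z)=\int\tr_V(z\eps_j^2)\in\End(P_j)$. Then \eqref{E:20} gives
\begin{equation}\label{E:D}
u_0D_\bullet(z)u_0^{-1}-1\otimes D_j(z)=\gamma(z)\otimes1\qquad\text{on }V'\otimes P_j.
\end{equation}
A change of splitting which preserves $\eps^1_j=0$ changes $\eps_j^2$ by a commutator with $e$. So $D_j$ is independent of the splitting, and is therefore $S$-equivariant.

Take for $z$ the logarithm of the unipotent part of Frobenius. It is fixed by $S$, so each $D_j(z)$ is an equivariant endomorphism of $P_j$, that is, a scalar. The left side of \eqref{E:D} is then diagonalizable and the right side is nilpotent. Hence $z=0$, which is the first claim.

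Now let $z$ be arbitrary, and let $v\in H^1(W,\C)$ be the valuation. Pairing \eqref{E:11} with $a=vz$ shows that $v\gamma(z)=0$ in $H^1(W,\End V')$. So the Frobenius-fixed element $\gamma(z)|_{V'}$ lies in the image of $\op{Frob}-1$. By semisimplicity it is zero. Taking $V'$ faithful gives $z=0$.
\end{proof}

\noindent\underline{\textbf{The discrete parameter}}
\vskip 5pt

By Proposition \ref{P:finite}, $\varphi$ is given by a Weil--Deligne pair $(\lambda,N)$, with $[N,e]=0$.

\begin{Lem}\label{L:Lie}
Let $\Lambda$ be a finite group of automorphisms of $\g$ which commutes with $\lambda(W)$ and fixes $N$ and $e$. Then $\lambda=\phi^{ss}$ for a discrete parameter $\phi$ whose $\mathfrak{sl}_2$-triple is fixed by $\Lambda$.
\end{Lem}
\begin{proof}
Write the polar decomposition as $\lambda(w)=\lambda_0(w)|w|^{h/2}$, with $\lambda_0$ bounded. We have $h\in\g$, as the central character is unitary. Let $\fl\subset\g$ be the reductive subalgebra fixed by $\lambda_0(W)$ and $\Lambda$, graded by $\op{ad}h$. Then $N\in\fl_2$ and $e\in\fl_{-2}$.

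By Proposition \ref{P:finite}, $\op{ad}e$ embeds the centralizer $\fl_0^N$ into $\fl_{-2}^N$. The latter space is dual to $\fl_2/[\fl_0,N]$. Hence $\dim\fl_0\le\dim\fl_2$. By Vinberg's theorem there is $N'\in\fl_2$ with $[\fl_0,N']=\fl_2$, and so $\fl_0^{N'}=0$. Complete $N'$ to a graded $\mathfrak{sl}_2$-triple in $\fl$, with neutral element $h'$. Then $h-h'\in\fl_0^{N'}=0$.

So $\lambda_0$ and this triple define a tempered $\phi$ with $\phi^{ss}=\lambda$. For $\Lambda=1$, the equality $\fl_0^{N'}=0$ shows that $\phi$ is discrete. The conjugacy class of $\phi$ is determined by $\lambda$, so $\phi$ is discrete for every $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:blocks}]
Lemma \ref{L:Lie} with $\Lambda=S/Z$ gives $\phi$, together with an inclusion $S\subset S_\phi$. The inclusion is canonical up to conjugacy, since the open orbit in $\fl_2$ is unique.

The group $Z$ acts trivially on $\R_0$, because $\F_0$ lives on one component. The finite group $S/Z$ acts with finite multiplicities, so $\R_0$ is finite dimensional. Having no stable right ideals, it is semisimple, and $S$ permutes its simple factors transitively. Let $H$ be the stabilizer of one factor. Morita equivalence identifies $S$-equivariant $\R_0$-modules with $\alpha$-projective representations of $H$, for some $\alpha$, compatibly with tensoring by $V$. Every simple equivariant module is a summand of some $V\otimes\R_0$, and so is one of the $P_i$.
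\end{proof}

\begin{Cor}\label{C:tempered}
If $b$ is basic and $\pi$ is a tempered representation of $G_b(F)$, then $\lambda_\pi=\phi^{ss}$ for a unique tempered $\phi$. If $\phi$ is discrete, then $\phi^{ss}$ is not induced.
\end{Cor}
\begin{proof}
If $\lambda_\pi$ is induced, the first claim follows by induction on $\dim G$. If not, $\pi$ is a discrete series and Theorem \ref{T:blocks} applies. If $\phi$ is tempered and $\phi^{ss}$ is induced, the first claim shows that $\phi$ factors through a proper Levi subgroup.
\end{proof}

\section{\bf From $G$ to its Derived Group and Back}\label{S:derived}

For discrete $\phi$ and basic $b$, let $\Pi_\phi(G_b)$ be the set of discrete series of $G_b(F)$ with parameter $\phi^{ss}$. Theorem \ref{T:blocks} applies to these sets. Let $\la\ ,\ \ra$ be the elliptic inner product, for which discrete series characters are orthonormal, and let $d(\pi)$ be the formal degree. A combination of discrete series characters is stable as soon as it is stable on the elliptic set \cite[Theorem 6.1]{A2}.

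We recall the character formula of \cite[\S\S6.5, 7.1]{HKW}. Let $\F$ be locally finite on the component of $b$, and let $\Theta_\F$ be the character of $i_b^*\F$. Suppose that $T_V\F$ lives on the component of the basic element $b'$. For strongly regular elliptic $x\in G_{b'}(F)$ with centralizer $T_x$,
\begin{equation}\label{E:HKW}
\Theta_{T_V\F}(x)=\pm\sum_{\mu\in X_*(T_x)}\dim V_\mu\cdot\Theta_\F(x_\mu).
\end{equation}
Here $V$ is irreducible, and $x_\mu\in G_b(F)$ is the stable conjugate of $x$ with invariant $\mu\in X_*(T_x)_\Gamma$. The sign is $+$ if $V$ is trivial on $Z(\hG)$. The non-basic stalks of $\F$ contribute nothing on the elliptic set.

Put $\deg\Theta=\sum_\pi d(\pi)\la\Theta,\Theta_\pi\ra$. By the Plancherel formula and the Shalika germ expansion, $\deg\Theta$ is a fixed non-zero multiple of the term of homogeneity zero in the germ of $\Theta$ at $1$ on the elliptic set. That term is a constant function \cite{Rog}. So \eqref{E:HKW} multiplies $\deg$ by a non-zero constant, which is $\dim V$ when $V$ is trivial on $Z(\hG)$.

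\begin{Prop}\label{P:stable}
Let $B$ be a block with group $H$, and let $b$ be basic. Put $\Theta_B^b=\sum\dim\tau_\pi\cdot\Theta_\pi$, summed over $\pi\in B\cap\Pi_\phi(G_b)$. Then:
\begin{enumerate}[(a)]
\item $\la\Theta^b_B,\Theta^b_B\ra=\#H/Z$, and $d(\pi)$ is proportional to $\dim\tau_\pi$ on $B\cap\Pi_\phi(G_b)$.
\item Averaging over elliptic stable classes preserves the span of $B\cap\Pi_\phi(G_b)$, and the stable elements of this span are the multiples of $\Theta^b_B$.
\item $\Theta_B^b$ is, up to sign, the transfer of $\Theta^1_B$ to $G_b$.
\end{enumerate}
\end{Prop}
\begin{proof}
The members of $B$ on $G_b$ correspond to the $\tau$ with one given character of $Z$. The squares of their dimensions add up to $\#H/Z$.

Let $V=1\oplus\g$, a faithful self-dual representation of $H/Z$. Let $m^+$ be the matrix of $V\otimes-$ on these $\tau$, and $m$ the matrix of $T_V$ on the corresponding characters. Then $m\le m^+$ entrywise. The matrix $m^+$ is symmetric and irreducible, with positive eigenvector $(\dim\tau_\pi)$ and eigenvalue $\dim V$. The positive vector $(d(\pi))$ is an eigenvector of $m$ with the same eigenvalue. Pairing the two vectors gives $m=m^+$. By Perron--Frobenius the eigenspace is a line, which proves (a).

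By \eqref{E:HKW}, $T_V$ acts on functions on each elliptic stable class. The eigenvalues are $\tr(s|V)$, $s\in\hat T_x^\Gamma/Z$, and $s=1$ corresponds to the constant functions (cf.\ \cite[\S2]{KV}). Only finitely many values occur, and $\tr(s|V)=\dim V$ only for $s=1$. So stable averaging is the projection onto the eigenvalue $\dim V$, and it is a polynomial in $T_V$. This proves (b).

Finally, apply \eqref{E:HKW} to $\Theta^1_B$, with an irreducible $V$ that moves the component of $1$ to that of $b$. It shows that the transfer of $\Theta_B^1$ lies in the span of $B\cap\Pi_\phi(G_b)$ and has rational coefficients. Transfer preserves elliptic norms, so (c) follows from (a) and (b).
\end{proof}

Fix a Whittaker datum. Let $\wh$ be the linear form on virtual characters of $G(F)$ which counts Whittaker functionals. On stable characters it is independent of the datum, since they are invariant under $G_{ad}(F)$.
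\vskip 10pt

\noindent{\bf \underline{Property (P)}}
\begin{enumerate}[(P1)]
\item Every discrete series of $G(F)$ lies in $\Pi_\phi(G)$ for some discrete $\phi$.
\item For each discrete $\phi$, the stable combinations of $\Pi_\phi(G)$ form a line. It contains an element $\Theta_\phi$ with $\wh(\Theta_\phi)=1$ and $\la\Theta_\phi,\Theta_\phi\ra=\#\bar S_\phi$.
\end{enumerate}

\begin{Cor}\label{C:discrete}
Assume (P). For each discrete $\phi$, the set $\Pi_\phi(G)$ has a unique generic member $\pi_1$, and there is a canonical bijection
\[ \Irr(S_\phi)\longrightarrow\coprod_{b\text{ basic}}\Pi_\phi(G_b),\qquad\rho\mapsto\pi_\rho, \]
under which $\rho|_Z$ is $\kappa(b)$ and, up to shifts,
\[ T_V\F_{\pi_1}=\bigoplus_\rho\Hom_{S_\phi}(\rho,V)\otimes\F_{\pi_\rho}. \]
Every discrete series of every $G_b(F)$, $b$ basic, is obtained in this way.
\end{Cor}
\begin{proof}
By Proposition \ref{P:stable} there is exactly one block $B$, and $\Theta^1_B=n\Theta_\phi$ with $n=\wh(\Theta_B^1)$ a positive integer. Then $n^2\#\bar S_\phi=\#H/Z$, so $n=1$ and $H=S=S_\phi$. Thus there is one generic member $\pi_1$, and $\dim\tau_{\pi_1}=1$. Taking $\F_0=\F_{\pi_1}$ we get $\R_0=\C$, and $\Phi$ gives the bijection.

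Let $\pi$ be any discrete series of $G_b(F)$. Choose an irreducible $V$ such that $\F=T_Vi_{b!}\pi$ lives on the neutral component. Then $\deg\Theta_\F\ne0$. Expand $\Theta_\F$ in standard modules; all of them have parameter $\lambda_\pi$. The only standard modules on which $\deg$ is non-zero are the discrete series. So $\lambda_\pi$ is the parameter of a discrete series of $G(F)$, and (P1) applies.
\end{proof}

\begin{Thm}\label{T:isogeny}
Property (P) holds for $G$ if and only if it holds for $G'=G_{der}$.
\end{Thm}
\begin{proof}
Since $G'$ is simply connected, the characters of $G(F)/G'(F)$ are the elements of $H^1(W,Z(\hG))$. Discrete series of $G'(F)$ are the constituents of restrictions of discrete series of $G(F)$. Parameters of $G'$ lift to $G$ \cite{Lab}, uniquely up to twist. By (F3), the two statements (P1) are equivalent. Moreover, if $\phi$ is discrete with image $\phi'$, then $\Pi_{\phi'}(G')$ consists of the constituents of restrictions of members of $\Pi_\phi(G)$.

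Put $I(\phi)=\{\chi:\phi\otimes\chi\cong\phi\}$. As in \cite[Proposition 2.9]{GT}, taking commutators with $\phi$ gives an exact sequence
\[ \begin{CD} 1@>>>\bar S_\phi@>>>S_{\phi'}@>>>I(\phi)@>>>1.\end{CD} \]
For $\Theta_1,\Theta_2$ in the span of $\Pi_\phi(G)$, Frobenius reciprocity gives
\begin{equation}\label{E:res}
\la\Res\Theta_1,\Res\Theta_2\ra=\sum_{\chi\in I(\phi)}\la\Theta_1,\Theta_2\otimes\chi\ra.
\end{equation}
Restriction preserves $\wh$. It also commutes with stable averaging, since an element of $G'(F)$ has the same stable class in $G'$ and in $G$.

Assume (P) for $G$. A stable combination of $\Pi_{\phi'}(G')$ is $G(F)$-invariant, so it is the restriction of a combination of $\Pi_\phi(G)$. After averaging, the latter is stable. So the stable combinations are the multiples of $\Theta_{\phi'}=\Res\Theta_\phi$. By uniqueness, $\Theta_\phi\otimes\chi=\Theta_\phi$ for $\chi\in I(\phi)$. So \eqref{E:res} gives $\la\Theta_{\phi'},\Theta_{\phi'}\ra=\#I(\phi)\cdot\#\bar S_\phi=\#S_{\phi'}$.

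Assume (P) for $G'$. Then $\Pi_\phi(G)$ is non-empty. For a block $B$ we have $\Res\Theta^1_B=n\Theta_{\phi'}$, with $n=\wh(\Theta_B^1)$ a positive integer. By \eqref{E:res} and the Cauchy--Schwarz inequality,
\[ n^2\,\#I(\phi)\,\#\bar S_\phi=\sum_{\chi\in I(\phi)}\la\Theta^1_B,\Theta^1_B\otimes\chi\ra\le\#I(\phi)\cdot\#H/Z\le\#I(\phi)\,\#\bar S_\phi. \]
So $n=1$, $H=S_\phi$, and $\Theta^1_B$ is fixed by $I(\phi)$. If there were a second block $B'$, then \eqref{E:res} would give $\la\Res\Theta^1_B,\Res\Theta^1_{B'}\ra=0$. This is impossible, as both restrictions equal $\Theta_{\phi'}$. So (P2) holds with $\Theta_\phi=\Theta^1_B$.
\end{proof}

\section{\bf The Classical Groups}\label{S:classical}

\begin{Thm}\label{T:P}
Property (P) holds if $G$ is of classical type.
\end{Thm}

Property (P) passes to products and Weil restrictions. By Theorem \ref{T:isogeny}, it suffices to treat $\GL_n$, where it is known by (F3), and the quasi-split groups $\Sp_{2n}$, $\op{U}_n$, $\GSpin_{2n+1}$ and $\GSpin_{2n}$. Let $G$ be one of the latter. Let $\iota$ be the usual outer automorphism in the last case, and the identity otherwise.

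For a discrete parameter $\psi$, write $std(\psi)=\bigoplus_{i=1}^r\rho_i\boxtimes S_{a_i}$ for its standard representation (its base change, for $\op U_n$), with $S_a$ the $a$-dimensional irreducible representation of $\SL_2(\C)$. For $\GSpin$, let $\chi$ be its similitude character. The discrete series of $G(F)$ are partitioned into non-empty finite $\iota$-stable sets $\tilde\Pi_\psi$, indexed by the $\iota$-orbits of discrete parameters and having the expected central characters. We use the following facts.
\begin{enumerate}[(M1)]
\item The $\iota$-invariant stable combinations of $\tilde\Pi_\psi$ form a line. For $\GSpin$, its twisted transfer is spanned by the twisted character of the representation of $\GL_{2n}\times\GL_1$ with parameter $(std(\psi),\chi)$.
\item Let $\psi^+$ be obtained by replacing each $a_i$ by $a_i+2$. For $\pi\in\tilde\Pi_\psi$, some member of $\tilde\Pi_{\psi^+}$ has $\bigotimes_i\rho_i|\cdot|^{(a_i+1)/2}\otimes\pi$, suitably ordered, in its Jacquet module.
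\item Let $\sigma$ be a discrete series of a maximal Levi subgroup. Harish-Chandra's function $\mu$ vanishes at $\sigma$ if and only if the connected centralizer in $\hG$ of the parameter of $\sigma$ is non-abelian.
\item Suppose that $G$ is $\Sp_{2n}$ or $\op U_n$, or that $\chi=1$, so that we are dealing with a special orthogonal group. Let $o\in\{1,2\}$ be the size of the $\iota$-orbit of $\psi$. Then $\tilde\Pi_\psi$ has $o\cdot\#\bar S_\psi$ members, their sum is stable, and $o$ of them are generic. If $o=1$, they are all fixed by $\iota$.
\end{enumerate}
The first three are in \cite{Moe}. For (M2) see the proof in \S2.8 there. Statement (M3) is the description of the parameter by Jordan blocks and reducibility, and it also holds for $\GL_n$. For (M4) see \cite[Theorems 2.2.1, 2.2.4]{A3}, \cite{Mok} and \cite{At}.

\begin{Lem}\label{L:compat}
If $\pi\in\tilde\Pi_\psi$, then $\lambda_\pi=\psi^{ss}$ up to $\iota$.
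\end{Lem}
\begin{proof}
Iterating (M2) gives discrete series $\pi_k\in\tilde\Pi_{\psi_k}$, where $\psi_k$ has blocks of sizes $a_i+2k$. By (F3), the virtual representation $\delta=std(\lambda_{\pi_k})-std(\psi_k^{ss})$ is independent of $k$. Fix a bounded irreducible $\rho$, and let $\delta(x)$ be the multiplicity of $\rho|\cdot|^x$ in $\delta$.

By Corollary \ref{C:tempered}, the multiplicity of $\rho|\cdot|^x$ in $std(\lambda_{\pi_k})$ is even in $x$, and does not increase when $x\ge0$ is replaced by $x+1$. For $k$ large, the multiplicities in $std(\psi_k^{ss})$ at $x$ and $x+1$ are equal. So $\delta(x)\ge\delta(x+1)$ for all $x\ge0$, and hence $\delta$ is effective. Its dimension is zero, so $\delta=0$. The standard representation and the central character determine the parameter up to $\iota$.
\end{proof}

This proves (P1). It also proves (P2) in the cases covered by (M4), and by twisting whenever $\chi$ is a square. The remaining cases need one more lemma.

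\begin{Lem}\label{L:GSpin}
Let $G=\GSpin_m$, and let $\Theta$ span the line in (M1). Then $\wh(\Theta)\ne0$, and $\la\Theta,\Theta\ra/|\wh(\Theta)|^2$ is $2^{r-1}$ for $m$ odd and $2^{r-2}$ for $m$ even.
\end{Lem}
\begin{proof}
For $\chi=1$ this follows from (M4). Let $\theta$ be the pinned involution of $\GL_{2n}\times\GL_1$ defining the twisted group. Scale $\Theta$ so that it transfers to the character $\tilde\Theta$ of a unitary extension of the representation in (M1). It suffices to show that $2^{-r}\la\Theta,\Theta\ra$ and $|\wh(\Theta)|$ depend only on $G$.

Transfer multiplies elliptic inner products by a constant \cite[I.4.17]{MW1}. By the twisted orthogonality relations \cite[\S7.3]{MW2}, the squared norm of $\tilde\Theta$ is a constant times $2^r$. This proves the first assertion.

For the second we follow the method of Konno \cite{Kon}. By Rodier's formula, $\wh(\Theta)$ is a constant times the limit of the normalized character $|D(x)|^{1/2}\Theta(x)$, as $x$ tends to $1$ along a regular ray in $T(F)$. Such an $x$ is a norm of $\exp(X)\theta$, with $X$ tending to $0$ along a ray in $\mathfrak{sp}_{2n}\oplus\mathfrak{gl}_1$. Every norm of $\exp(X)\theta$ is stably conjugate to $x$ or $\iota(x)$. So the two normalized characters have the same absolute value, up to a constant.

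In the germ expansion of $\tilde\Theta$ at $\theta$, only the regular nilpotent orbits $\mathcal O$ survive in the limit. Thus $|\wh(\Theta)|=|\sum a_{\mathcal O}c_{\mathcal O}(\tilde\Theta)|$, with constants $a_{\mathcal O}$ depending only on $G$. By the twisted Rodier formula \cite{Kon,Var}, $c_{\mathcal O}(\tilde\Theta)$ is a constant times the trace of $\theta$ on a line of Whittaker functionals. Its absolute value is therefore independent of $\psi$.

Finally, $\GSp_{2n}(F)$ permutes the orbits $\mathcal O$ transitively, and an element of similitude $t$ conjugates $\theta$ to $(t,t^{-n})\theta$. So the ratios of the $c_{\mathcal O}(\tilde\Theta)$ are values of $\det(std(\psi))\chi^{-n}$. This is the discriminant character of $G$, which is also independent of $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:P}]
We may assume that $G=\GSpin_m$ and that $\chi$ is not a square. Then all summands of $std(\psi)$ have even dimension, and $\#\bar S_\psi=2^{r-1}$. For $m$ odd, (P2) follows from (M1) and the two lemmas.

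For $m$ even we have $\psi\not\cong\psi^\iota$, and Lemma \ref{L:compat} gives $\tilde\Pi_\psi=\Pi_\psi(G)\sqcup\iota\Pi_\psi(G)$. By (M1), the stable combinations of $\Pi_\psi(G)$ are the multiples of one element $\Theta'$. Lemma \ref{L:GSpin} for $\Theta=\Theta'+\iota\Theta'$ gives $\la\Theta',\Theta'\ra/|\wh(\Theta')|^2=2^{r-1}$.
\end{proof}

\section{\bf Tempered $L$-packets}\label{S:tempered}

Let $G$ be of classical type and let $b$ be basic. All Levi subgroups $M$ of $G$ are of classical type, so Corollary \ref{C:discrete} applies to them. Put $\hat A=(Z(\hat M)^\Gamma\cap\hG_{der})^0$, so that $Z(\hat M)^\Gamma=Z\hat A$. By Kottwitz's classification of basic elements, $M$ transfers to $G_b$ exactly when $\kappa(b)$ extends to a character of $Z\hat A$ trivial on $\hat A$. The extension is then $\kappa(c)$, for the unique basic $c\in B(M)$ with image $b$.

\begin{Lem}\label{L:mu}
Let $M$ be maximal, let $\phi$ be a discrete parameter of $M$, and let $\sigma\in\Pi_\phi(M_c)$. Then $\mu(\sigma)=0$ if and only if the connected centralizer of $\phi$ in $\hG$ is non-abelian.
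\end{Lem}
\begin{proof}
Both conditions are unchanged on passing between $G$ and $G_{der}$, and they involve only the simple factor not contained in $M$. So for $b=1$ the lemma follows from (M3) and Lemma \ref{L:compat}.

For general $b$ we use the argument of Shahidi \cite[\S9]{Sh}. Let $a$ be a Weyl-invariant Paley--Wiener function on the discrete series of $M_c(F)$. There is a test function $f$ on $G_b(F)$ with $\tr\Ind\sigma(f)=a(\sigma)$, whose trace vanishes on all the other elements of Arthur's basis of induced elliptic tempered characters. Choose $a^*$ and $f^*$ likewise for $G$.

By Proposition \ref{P:stable}, stable averaging and transfer preserve the span of the discrete series and its orthogonal complement. So by \cite[Theorems 6.1, 6.2]{A2}, $f$ and $f^*$ match provided that
\[ \sum_{\sigma_\rho\in\Pi_\phi(M_c)}\dim\rho\cdot a(\sigma_\rho)=\pm\sum_{\sigma_\rho\in\Pi_\phi(M)}\dim\rho\cdot a^*(\sigma_\rho)\qquad\text{for all }\phi, \]
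with the signs of Proposition \ref{P:stable}(c). In that case $f(1)=\pm f^*(1)$ by \cite[Proposition 2]{Kot}. The Plancherel formula then gives
\[ \int d(\sigma)\mu(\sigma)a(\sigma)\,d\sigma=C\int d(\sigma^*)\mu(\sigma^*)a^*(\sigma^*)\,d\sigma^*, \]
with a constant $C\ne0$. Recall that $d(\sigma_\rho)$ is proportional to $\dim\rho$. Taking $a^*=0$, and then $a=0$, shows that $\mu$ is constant on the packets of $M_c$ and of $M$. The identity for general $a$ then shows that the two functions $\mu$ are proportional along each family of unramified twists. So they have the same zeros.
\end{proof}

Let $\phi$ be a tempered parameter of $G$. It comes from a discrete parameter of a Levi subgroup $M$, and this pair is unique up to conjugacy. If $M$ transfers to $G_b$, let $\Pi_\phi(G_b)$ be the set of constituents of the representations $\Ind\sigma$, $\sigma\in\Pi_\phi(M_c)$. These sets partition the tempered dual of $G_b(F)$. Put $S_M=S_\phi\cap\hat M$ and $\mathcal S_\phi=S_\phi/(S_\phi\cap\hG_{der})^0$.

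\begin{Prop}\label{P:Rgroup}
There is a bijection $\rho\mapsto\pi_\rho$ from $\Irr(\mathcal S_\phi,\kappa(b))$ to $\Pi_\phi(G_b)$, such that the multiplicity of $\pi_\rho$ in $\Ind\sigma_\tau$ is that of $\tau$ in $\rho|_{S_M}$.
\end{Prop}
\begin{proof}
The torus $\hat A$ is maximal in $(S_\phi\cap\hG_{der})^0$. Let $S^\natural$ be the normalizer in $S_\phi$ of $\hat A$ and of a system of positive roots. Then $\mathcal S_\phi=S^\natural/\hat A$. The stabilizer of $\phi$ in the Weyl group of $M$ is $W^0\rtimes R$, where $W^0$ is the Weyl group of $S_\phi^0$ and $R=S^\natural/S_M$.

Apply Lemma \ref{L:mu} in each Levi subgroup in which $M$ is maximal. It shows that $W^0$ fixes every $\sigma\in\Pi_\phi(M_c)$, and that the $R$-group of $\sigma$ is its stabilizer $R_\sigma$ in $R$. By \cite[\S2]{A1}, $\End(\Ind\sigma)$ is a twisted group algebra of $R_\sigma$. Its cocycle is the obstruction to extending $\sigma$ to the preimage of $R_\sigma$ in the normalizer of $M_c$ in $G_b(F)$. By Clifford theory, it suffices to show that $\tau\mapsto\sigma_\tau$ is $R$-equivariant, and matches this obstruction with that for $\tau$ in $S^\natural$.

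Take $M$ standard, and let the Whittaker data come from a pinning of $G$. Represent $R$ by Weyl elements preserving the simple roots of $M$, with Tits lifts $n_r\in G(F)$ and $\hat n_r\in\hG^\Gamma$. These induce dual actions of $R$ on $M$ and $\hat M$ by pinned automorphisms. So $R$ acts on $\Bun_M$, compatibly with the Hecke operators, their Weil group actions and the geometric class $\mathfrak c$. The generic member $\sigma_1\in\Pi_\phi(M)$ is fixed by $R$, and it becomes $R$-equivariant when we normalize by its Whittaker functional.

Run \S\ref{S:param} for $M$ with $\F_0=\F_{\sigma_1}$. Now $\hat M\rtimes R$ acts on $\R$, and the functor $P$ is $R$-equivariant. The stabilizer $\tilde S$ of $(\varphi,e)$ in $\hat M\rtimes R$ is an extension of $R$ by $S=S_M$. By Lemma \ref{L:Lie}, applied to the image of $\tilde S$, we may assume that $\tilde S$ is the centralizer of $\phi$ in $\hat M\rtimes R$. Thus $\tau\mapsto\sigma_\tau$ is equivariant. It matches the obstruction for $\tau$ in $\tilde S$ with the obstruction for $\sigma_\tau$ under the pinned action.

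The two extensions we want differ from these by the Tits cocycles
\[ t=n_rn_{r'}n_{rr'}^{-1}\in Z(M)(F),\qquad \hat t=\hat n_r\hat n_{r'}\hat n_{rr'}^{-1}. \]
The first changes the obstruction by $\omega\circ t$, where $\omega$ is the central character attached to $\phi$. This class is trivial on $R$. Indeed, it is the cocycle of $\End(\Ind\sigma_1)$ for the quasi-split group, and that algebra acts on a line of Whittaker functionals.

The second changes the obstruction by $\kappa(c)\circ\hat t$. By \cite[Lemma 2.1.A]{LS}, $\hat t$ is the value at $-1$ of the sum of the coroots in an intersection of unipotent radicals of $\Gamma$-stable parabolic subgroups with Levi factor $\hat M$. This sum is a cocharacter of $\hat A$, on which $\kappa(c)$ is trivial.
\end{proof}

It follows that
\[ \sum_\rho\dim\rho\cdot\Theta_{\pi_\rho}=\Ind\Big(\sum_\tau\dim\tau\cdot\Theta_{\sigma_\tau}\Big). \]
So the left side is stable. For $b=1$, the form $\wh$ takes the value $1$ on it, so the packet has exactly one generic member.

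\section{\bf Properties of $\L$}\label{S:properties}

We can now finish the proof of the Main Theorem.
\vskip 10pt

\noindent\underline{\textbf{Definition of the map $\L$}}
\vskip 5pt

Keep $G$ and $b$ as in \S\ref{S:tempered}. We have defined $\L$ on tempered representations of $G_b(F)$, and we extend it by the Langlands classification of representations and of parameters \cite{SZ}. A general $\phi$ is a positive twist of a tempered parameter of a Levi subgroup $M$, and $S_\phi\subset\hat M$. The group $\mathcal S_\phi$ for $G$ is the quotient of that for $M$ by the image of $\hat A$. So for every relevant $\phi$, the fiber is indexed by the non-empty set $\Irr(\mathcal S_\phi,\kappa(b))$.

Suppose that the center of $G$ is also connected. Then $\hG_{der}=\hG_{sc}$. Given an inner form of $G$ and the character $\zeta$ chosen for it, extend $\zeta$ to an algebraic character of $Z(\hG)$. Its restriction to $Z$ is $\kappa(b)$, for a basic $b$ such that $G_b$ is this inner form. Extending representations from $S_\phi$ to $S_\phi Z(\hG)$ by this character, and restricting to $S_\phi Z(\hG)\cap\hG_{sc}$, gives
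\[ \Irr(\mathcal S_\phi,\kappa(b))\cong\Irr(A_\phi,\zeta). \]

Finally, let $G$ be any group of classical type. Choose a $z$-embedding $G\to G_1$ \cite[\S5.1]{Kal1}. Then $G_1$ has connected center, $G_1(F)=G(F)Z(G_1)(F)$, and every parameter of $G$ lifts to $G_1$, uniquely up to twist and without changing $A_\phi$. Restriction is a bijection from the packet of a lift onto a set $\Pi_\phi$ which is independent of the lift, and these sets partition $\Pi(G)$.

Next choose a $z$-extension $G_2\to G_1$. The representations and parameters of $G_1$ are those of $G_2$ with trivial central character on the kernel, and again $A_\phi$ is unchanged. The group $G_2$ has connected center and simply connected derived group, so it has just been treated. This defines $\L$ and the bijections for $G$. The same reduction extends the first claim of Corollary \ref{C:tempered} to all connected reductive groups.
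\vskip 10pt

\noindent\underline{\textbf{Verification of the properties}}
\begin{enumerate}[(i)]
\item This holds for discrete series by definition, and in general by (F3).
\item The first statement holds by construction. Uniqueness follows because a tempered $\phi$ is determined by $\phi^{ss}$.
\item The first statement follows from (i), (ii) and (F3). The second is (F3) and Lemma \ref{L:compat}.
\item This was shown at the end of \S\ref{S:tempered}.
\item This is Proposition \ref{P:stable}(a).
\end{enumerate}
Properties (iv) and (v) are clearly preserved by the two reductions above. The Main Theorem is proved.

\begin{thebibliography}{AGIKMS}
\bibitem[A1]{A1} J. Arthur, {\em On elliptic tempered characters}, Acta Math. 171 (1993).
\bibitem[A2]{A2} J. Arthur, {\em On local character relations}, Selecta Math. 2 (1996).
\bibitem[A3]{A3} J. Arthur, {\em The endoscopic classification of representations}, AMS Colloq. Publ. 61 (2013).
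\bibitem[At]{At} H. Atobe, {\em On the uniqueness of generic representations in an $L$-packet}, IMRN (2017).
\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, {\em Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.
\bibitem[BS]{BS} B. Bhatt and P. Scholze, {\em Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).
\bibitem[CF]{CF} S. Cotner and T. Feng, {\em Local Langlands functoriality for Yu's supercuspidals II}, arXiv:2609.16387.
\bibitem[DHKZ]{DHKZ} P. Daniels, P. van Hoften, D. Kim and M. Zhang, {\em Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
\bibitem[FS]{FS} L. Fargues and P. Scholze, {\em Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[GHS]{GHS} W. T. Gan, M. Harris and W. Sawin, {\em Local parameters of supercuspidal representations}, Forum Math. Pi 12 (2024).
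\bibitem[GT]{GT} W. T. Gan and S. Takeda, {\em The local Langlands conjecture for $\Sp(4)$}, IMRN (2010).
\bibitem[GK]{GK} S. Gelbart and A. Knapp, {\em $L$-indistinguishability and $R$ groups for the special linear group}, Adv. Math. 43 (1982).
\bibitem[Gi]{Gi} V. Ginzburg, {\em Perverse sheaves on a loop group and Langlands' duality}, arXiv:alg-geom/9511007.
\bibitem[GHM]{GHM} M. Goresky, G. Harder and R. MacPherson, {\em Weighted cohomology}, Invent. Math. 116 (1994).
\bibitem[Ham]{Ham} L. Hamann, {\em Compatibility of the Fargues--Scholze and Gan--Takeda local Langlands}, arXiv:2109.01210.
\bibitem[HHS]{HHS} L. Hamann, D. Hansen and P. Scholze, {\em Geometric Eisenstein series I: finiteness theorems}, arXiv:2409.07363.
\bibitem[HKW]{HKW} D. Hansen, T. Kaletha and J. Weinstein, {\em On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).
\bibitem[HS]{HS} K. Hiraga and H. Saito, {\em On $L$-packets for inner forms of $\SL_n$}, Mem. AMS 215 (2012).
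\bibitem[Ka1]{Kal1} T. Kaletha, {\em Rigid inner forms vs isocrystals}, J. Eur. Math. Soc. 20 (2018).
\bibitem[Ka2]{Kal2} T. Kaletha, {\em Supercuspidal $L$-packets}, arXiv:1912.03274.
\bibitem[KV]{KV} D. Kazhdan and Y. Varshavsky, {\em Endoscopic decomposition of elliptic Fargues--Scholze $L$-packets}, arXiv:2503.00621.
\bibitem[Kon]{Kon} T. Konno, {\em Twisted endoscopy and the generic packet conjecture}, Israel J. Math. 129 (2002).
\bibitem[Kot]{Kot} R. Kottwitz, {\em Tamagawa numbers}, Ann. of Math. 127 (1988).
\bibitem[Lab]{Lab} J.-P. Labesse, {\em Cohomologie, $L$-groupes et fonctorialit\'e}, Compositio Math. 55 (1985).
\bibitem[LS]{LS} R. Langlands and D. Shelstad, {\em On the definition of transfer factors}, Math. Ann. 278 (1987).
\bibitem[Mey]{Mey} R. Meyer, {\em Homological algebra for Schwartz algebras of reductive $p$-adic groups}, in Noncommutative geometry and number theory, Vieweg (2006).
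\bibitem[M\oe]{Moe} C. M\oe glin, {\em Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de Langlands}, Contemp. Math. 614 (2014), arXiv:1212.5433.
\bibitem[MW1]{MW1} C. M\oe glin and J.-L. Waldspurger, {\em Stabilisation de la formule des traces tordue}, Progr. Math. 316--317 (2016).
\bibitem[MW2]{MW2} C. M\oe glin and J.-L. Waldspurger, {\em La formule des traces locale tordue}, Mem. AMS 251 (2018).
\bibitem[Mok]{Mok} C. P. Mok, {\em Endoscopic classification of representations of quasi-split unitary groups}, Mem. AMS 235 (2015).
\bibitem[Pe]{Peng} H. Peng, {\em Fargues--Scholze correspondence and endoscopic classification for special orthogonal and unitary groups}, preprint (2025).
\bibitem[Rog]{Rog} J. Rogawski, {\em An application of the building to orbital integrals}, Compositio Math. 42 (1980).
\bibitem[Sh]{Sh} F. Shahidi, {\em A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. 132 (1990).
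\bibitem[SZ]{SZ} A. Silberger and E.-W. Zink, {\em Langlands classification for $L$-parameters}, J. Algebra 511 (2018).
\bibitem[T]{Tame} {\em The local Langlands correspondence for tamely ramified groups}, preprint, arXiv:2612.18603.
\bibitem[Var]{Var} S. Varma, {\em On descent and the generic packet conjecture}, Forum Math. 29 (2017).
\bibitem[Xu]{Xu} B. Xu, {\em $L$-packets of quasisplit $GSp(2n)$ and $GO(2n)$}, Math. Ann. 370 (2018).
\end{thebibliography}

\end{document}
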